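# Hyperbolic manifolds with one cusp in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct orientable finite-volume hyperbolic $n$-manifolds with exactly one cusp for every $n\ge 4$. Such manifolds were previously known only in dimensions at most four. More generally, for every $k\geq1$, the number of orientable hyperbolic $n$-manifolds with exactly $k$ cusps, all toric, and volume at most $V$ grows at least like $V^{cV}$.

## 1. Introduction

Hyperbolic manifolds are complete and of finite volume, unless stated otherwise.

### Previous results

Long and Reid [LR1, LR2] asked whether one-cusped hyperbolic $n$-manifolds exist for $n\ge4$. Kolpakov and Martelli [KM] answered this for $n=4$. They proved that, for each $k\ge 1$, there are at least $C^{V\ln V}$ orientable $k$-cusped hyperbolic four-manifolds of volume at most $V$, for some $C>1$ and all large $V$. Further one-cusped four-manifolds were found by Slavich [Sl], Kolpakov–Slavich [KS] and Ratcliffe–Tschantz [RT].

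For $n\geq5$, existence is recorded as open by Chen and Rizzi [CR]. One-cusped *orbifolds* are known up to dimension 11 (see [St] and, for recent families, [GMZZ]). Stover [St] proved that there are no one-cusped arithmetic hyperbolic orbifolds in dimensions $n\ge30$.

### New results

**Theorem A.** *For every $n\ge4$ there is $c>0$ with the following property. For every $k\ge1$ and all $V\geq V_0(n,k)$, there are at least $V^{cV}$ pairwise non-homeomorphic connected orientable hyperbolic $n$-manifolds of volume at most $V$ with exactly $k$ cusps, each with cross-section an $(n-1)$-torus.*

Thus one-cusped hyperbolic manifolds exist in every dimension. The growth rate is optimal up to the value of $c$, by [BGLM]. By Stover's theorem, our one-cusped examples are non-arithmetic when $n\geq30$.

**Theorem B.** *For every $n\ge4$ and $k\ge1$, the orientable hyperbolic $n$-manifolds with exactly $k$ cusps, all toric, fall into infinitely many commensurability classes.*

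The proof has three steps.

1. We find an arithmetic manifold with an *embedded* totally geodesic hypersurface meeting *every* cusp (§3).
2. We pass to carefully chosen finite covers and cut along such hypersurfaces. The boundary components of the resulting pieces admit enough isometries to connect all the cusps (§§4–5).
3. We show that gluing copies of the pieces realizes every even permutation of the boundary cusps, and then close up (§§6–7).

Reading cusps as cycles of annular cusps is the idea of [KM]. Gluing arithmetic pieces goes back to Gromov and Piatetski-Shapiro [GPS]. The cone-off in §4 is that of Mosher–Sageev [MS] and Fujiwara–Manning [FM]. The local-to-global argument in §3 is in the spirit of Baker–Cooper [BC]. Matching boundary covers by means of (R4) below is a known technique; see [Sh].

### Results used

Besides textbook material, we use four theorems.

**(R1)** [BHW]; see also [KRS, Theorem 2.1]. Let $\Gamma$ have finite index in $O^+(f,\mathbb Z)$, where $f$ is an integral form of signature $(n,1)$. Every geometrically finite subgroup $\Delta\le\Gamma$ is separable: if $\gamma\in\Gamma\setminus\Delta$, then $\gamma\notin\Gamma'\Delta$ for some finite-index $\Gamma'\lhd\Gamma$.

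**(R2)** [Os, GM]. Let $\Gamma$ be the fundamental group of a hyperbolic manifold, with cusp subgroups $P_i$. If subgroups $\Lambda_i\lhd P_i$ avoid a certain finite set of nontrivial elements, then their normal closure in $\Gamma$ meets each $P_i$ exactly in $\Lambda_i$.

**(R3)** [BW, Theorem 1.4] and [Ag]. Let $G$ be a word-hyperbolic group. Suppose that for all distinct $u,v\in\partial G$ there are a quasiconvex codimension-one subgroup $C$ and a partition of $\partial G\setminus\partial C$ into two $C$-invariant open sets separating $u$ from $v$. Then $G$ is virtually compact special, and in particular virtually torsion-free.

**(R4)** This consequence of Wise's malnormal special quotient theorem [Wi] is [Sh, Theorem 1.4]. Let $D_1,\dots,D_s$ be an almost malnormal collection of quasiconvex subgroups of a virtually compact special hyperbolic group $G$. There are finite-index subgroups $\dot D_j\le D_j$ such that, for any finite-index $E_j\lhd D_j$ with $E_j\le\dot D_j$, some finite-index $G'\lhd G$ satisfies $G'\cap D_j=E_j$ for all $j$.

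## 2. The arithmetic setting

Fix $n\ge4$ and a quadratic form $f$ of signature $(n,1)$ whose bilinear form $\langle\cdot,\cdot\rangle$ is integral on $\mathbb Z^{n+1}$. It is isotropic over $\mathbb Q$ by Meyer's theorem. Use the hyperboloid model of $\mathbb H^n$, and put $\mathbf G=O^+(f,\mathbb Q)$. This group commensurates $O^+(f,\mathbb Z)$.

Let $\mathcal P\subset\partial\mathbb H^n$ be the set of rational points, called *cusp points*. Represent $p\in\mathcal P$ by a primitive future-pointing integral vector $e_p$, and consider the horoballs
$$B_p(\varepsilon)=\{x:-\langle x,e_p\rangle\le\varepsilon\}.$$
Fix $\varepsilon_0$ so that the $B_p(\varepsilon_0)$ are at mutual distance greater than $1$.

The principal congruence subgroup $\Gamma(3)$ is torsion-free and preserves orientation. By Minkowski's lemma, its cusp stabilizers are lattices of translations. Its stabilizer of a rational hyperplane preserves both sides and acts on that hyperplane with finite covolume. We denote stabilizers by subscripts.

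Choose $d>0$ which is the norm of a rational vector orthogonal to some $e_p$. Call $v^\perp$ *admissible* if $v$ is rational and $f(v)=d$. Admissible hyperplanes are dense among all hyperplanes. By Witt's theorem, every cusp point lies on one, and

$$\mathbf G\text{ is transitive on pairs }(H,p),\quad H\text{ admissible},\ p\in\mathcal P\cap\partial H. \tag{1}$$

By density and compactness, we can choose a finite union $\mathcal A$ of $\Gamma(3)$-orbits of admissible hyperplanes, called *walls*, with two properties:

- every cusp point lies on a wall;
- every unit geodesic segment starting outside the $B_p(\varepsilon_0)$ crosses a wall transversally.

The family $\mathcal A$ is locally finite. The primitive integral normals to walls have bounded norms, and inner products of integral vectors are integers. This has two consequences:

- crossing walls meet at angles at least some $\alpha>0$;
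- as $\varepsilon\to0$, the $B_p(\varepsilon)$ become uniformly far from each other and from the walls not through $p$.

Fix $B_p=B_p(\varepsilon_1)$, lying at depth greater than $2$ in $B_p(\varepsilon_0)$ and at distance greater than $1$ from all walls not through $p$.

A *system* is a set $\mathcal F\subset\mathcal A$ of pairwise disjoint walls that is invariant under a finite-index subgroup of $\Gamma(3)$. Write $P(\mathcal F)$ for the set of cusp points on its walls. The system is *full* if $P(\mathcal F)=\mathcal P$. It is *spaced* if any two of its walls through a cusp point $p$ are at Euclidean distance at least $2\pi$ on $\partial B_p$.

Let $\Gamma_*=\Gamma(q)$, where $q$ is a large multiple of $3$. Then **the $\Gamma_*$-orbits $\mathcal A_1,\dots,\mathcal A_s$ in $\mathcal A$ are spaced systems.**

Indeed, two distinct walls in one orbit have primitive normals $v\equiv v'\pmod q$ of equal norm. If the walls cross or are asymptotic, then $|\langle v,v'\rangle|\le f(v)$. For $q>2f(v)$ this forces $\langle v,v'\rangle=f(v)$, so they do not cross. If both pass through $p$, then $v'-v=te_p$ with $0\ne t\in q\mathbb Z$. Their distance on $\partial B_p$ is then $|t|\varepsilon_1/\sqrt{f(v)}$, which is at least $2\pi$ for large $q$.

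Taking $q$ large also ensures that every wall passes through two $\Gamma_*$-inequivalent cusp points. From now on, $\Gamma$ denotes a finite-index subgroup of $\Gamma_*$.

## 3. An embedded hypersurface meeting every cusp

Let $\mathcal H\subset\mathcal A$ be $\Gamma$-invariant. A *cluster* is a connected component of the union of its walls. A cusp point on some wall of $\mathcal H$ is *pure* if the walls of $\mathcal H$ through it are pairwise disjoint, and *mixed* otherwise.

**Lemma 3.1.** *Suppose that all cluster stabilizers are geometrically finite, and that no cluster contains two walls through the same pure point. Then there are a finite-index subgroup $\Gamma'\le\Gamma$, a homomorphism $\phi:\Gamma'\to\mathbb Z$, and an integer-valued function $h$ on clusters such that*
$$h(\gamma Z)=h(Z)+\phi(\gamma)\quad(\gamma\in\Gamma').$$
*Moreover, for every sufficiently large prime $\ell$, the group $\phi(\Gamma'_p)$ surjects onto $\mathbb Z/\ell$ for all pure $p$.*

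*Proof.* There are finitely many orbits of pairs of consecutive walls through a pure point. By (R1), we may replace $\Gamma$ by a finite-index normal subgroup so that the two walls of each such pair lie in $\Gamma$-inequivalent clusters.

Let $A$ be a free product of copies of $\mathbb Z/2$, one for each orbit of clusters. A generic path in $\mathbb H^n$ spells a word in $A$, with one letter for each wall crossed. A small loop around a codimension-two intersection crosses a single cluster an even number of times. Hence the element of $A$ depends only on the endpoints of the path. Paths from a base point to its translates therefore define a homomorphism $\rho:\Gamma\to A$. Changing the base point conjugates $\rho$.

A point close to a cluster $Z$ can be joined to its $\Gamma_Z$-translates without meeting other clusters. So $\rho(\Gamma_Z)$ is finite.

For pure $p$, choose equivariantly a translation $t_p\in\Gamma_p$ transverse to the walls through $p$. A straight segment on $\partial B_p$ representing $t_p$ spells a nonempty word in which cyclically consecutive letters are distinct. So $w_p=\rho(t_p)$ has infinite order.

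The group $A$ is virtually free. By M. Hall's theorem, some power of $w_p$ belongs to a basis of a free subgroup of finite index. The $w_p$ form finitely many conjugacy classes. Take such a free subgroup for one representative of each class, and let $A'\lhd A$ be a subgroup of finite index $u$ contained in all of them.

The conjugates of the $w_p^u$ give finitely many classes in $H_1(A';\mathbb Q)$, all nonzero. Choose $\psi:A'\to\mathbb Z$ nonzero on each class, and put $\Gamma'=\rho^{-1}(A')$ and $\phi=\psi\rho$.

The map $\phi$ vanishes on cluster stabilizers, so $h$ can be defined orbit by orbit. The groups $\phi(\Gamma'_p)$ for pure $p$ are finitely many nonzero subgroups of $\mathbb Z$. This gives the last assertion. ∎

**Lemma 3.2 (thinning).** *Let $\mathcal F$ be a system, let $r>0$, and let $Q\subset\mathbb H^n$ be $\Gamma(3)$-invariant with compact quotient. There is a system $\mathcal F'\subset\mathcal F$ with $P(\mathcal F')=P(\mathcal F)$ such that each closed $r$-ball centered in $Q$ meets at most one wall of $\mathcal F'$.*

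*Proof.* Call two distinct walls of $\mathcal F$ *near* if they meet a common such ball. There are finitely many orbits of near pairs. By (R1), we can choose $\Gamma$ preserving $\mathcal F$ so that near walls are inequivalent.

Apply Lemma 3.1; here the clusters are single walls. Choose an integer $D\geq1$ with $|h(H)-h(H')|<D$ for all near pairs. Number the $\Gamma'$-orbits of walls $1,\dots,t$, and add $jD$ to $h$ on the $j$-th orbit. Now every near pair satisfies
$$0<|h(H)-h(H')|<tD.$$

For a large prime $\ell>tD$, let $\mathcal F'=\{H:h(H)\equiv0 \bmod \ell\}$. This family is invariant under $\phi^{-1}(\ell\mathbb Z)$ and contains no near pair. Every wall of $\mathcal F$ through $p$ has a $\Gamma'_p$-translate in $\mathcal F'$. ∎

**Lemma 3.3.** *For any systems $\mathcal F_1,\mathcal F_2$, there is a system $\mathcal F$ with $P(\mathcal F)=P(\mathcal F_1)\cup P(\mathcal F_2)$.*

*Proof.* Remove any common walls from $\mathcal F_2$, and give the walls of $\mathcal F_i$ color $i$.

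*Constants.* There is $C=C(\alpha)$ with the following property. Let $A_1,A_2$ be either two crossing walls, or a wall and a horoball centered on its boundary at infinity. Then any $x\in A_1$ and $y\in A_2$ are joined in $A_1\cup A_2$ by a path of length at most $d(x,y)+C$. To see this, go from $x$ to its nearest point in $A_1\cap A_2$, and then to $y$. The angle at the corner is at least $\min(\alpha,\pi/2)$.

By the local-to-global principle [CDP, Chapter 3], there is $r$ such that a path is a quasigeodesic, with uniform constants, whenever each subpath of length at most $r$ exceeds the distance between its endpoints by at most $C$.

Choose horoballs $B'_p=B_p(\varepsilon)$ at distance greater than $2r$ from each other and from all walls not through $p$. Let $Q$ be the closed $r$-neighborhood of the complement of their union. Thin both systems by Lemma 3.2, using $Q$ and $r$. Choose $\Gamma$ preserving both, and put $\mathcal H=\mathcal F_1\cup\mathcal F_2$.

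Both colors occur at a mixed point, and any two walls of different colors through it cross. In particular, all walls through a mixed point lie in one cluster.

For a cluster $Z$, let $Z^+$ be its union with the horoballs $B'_p$ at its mixed points. This set is closed and rectifiably connected, so shortest paths in it exist.

*Claim: shortest paths in $Z^+$ are uniform quasigeodesics in $\mathbb H^n$.*

Consider a subpath of length at most $r$, from $x$ to $y$.

If $x\notin Q$, the subpath lies in some $B'_p$. If $p$ is mixed, then $B'_p\subset Z^+$. Otherwise the subpath lies in a single wall. In both cases it is a geodesic.

If $x\in Q$, the $r$-ball about $x$ meets at most one wall of each color and at most one horoball $B'_p$. If it meets $B'_p$, then the walls it meets pass through $p$. Consequently, the walls and mixed horoballs visited by the subpath intersect pairwise, in one of the two ways used to define $C$. Its length is therefore at most $d(x,y)+C$. This proves the claim.

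*The hypotheses of Lemma 3.1 hold.* Suppose that $Z$ contains two walls through a pure point $p$. They contain points at depth $t$ in $B'_p$ whose distance tends to zero as $t\to\infty$. A path in $Z^+$ between these points must leave $B'_p$, so it has length at least $2t$. This contradicts the claim.

The claim also makes $Z^+$ quasiconvex. The convex hull of the limit set of $\Gamma_Z$ thus lies in a bounded neighborhood of $Z^+$.

An element of $\Gamma$ that maps one constituent wall or horoball of $Z^+$ to another preserves $Z$. So there are finitely many $\Gamma_Z$-orbits of constituents, and $\Gamma_Z$ contains their full stabilizers. A bounded neighborhood of a constituent has finite volume modulo its stabilizer. Hence a neighborhood of the convex core of $\Gamma_Z$ has finite volume, and $\Gamma_Z$ is geometrically finite [Bo].

*Choice of walls.* Apply Lemma 3.1 and take a large prime $\ell$. In clusters with $h(Z)\equiv0\pmod\ell$, keep the walls of color 1. In all other clusters, keep the walls of color 2. The result is a system.

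A mixed point lies on a retained wall, because its cluster has walls of both colors through it. A wall through a pure point $p$ has $\Gamma'_p$-translates in clusters of every height modulo $\ell$, so one of these translates is retained. ∎

**Proposition 3.4.** *There is a full spaced system.*

*Proof.* Combine $\mathcal A_1,\dots,\mathcal A_s$ successively by Lemma 3.3 to obtain a full system. Then apply Lemma 3.2 with $Q=\bigcup_p\partial B_p$ and $r=2\pi$. ∎

## 4. Prescribing covers of the hypersurface

Let $\mathcal F$ be a full spaced $\Gamma$-invariant system. It projects to an embedded two-sided totally geodesic hypersurface $\Sigma$ in $M=\Gamma\backslash\mathbb H^n$. We call the cusps of hypersurfaces *ends*.

Let $\mathcal I$ be the bipartite graph on $\mathcal F\sqcup\mathcal P$ in which $H$ is adjacent to $p$ when $p\in\partial H$. The quotient $\Gamma\backslash\mathcal I$ has a vertex for each component of $\Sigma$, a vertex for each cusp of $M$, and an edge for each end of $\Sigma$.

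Call $(\Gamma,\mathcal F)$ *clean* if this quotient has no cycle of length at most $6$ and each cusp vertex has degree at least $2$. A double edge counts as a cycle of length $2$.

Let $V_p\cong\mathbb Q^{n-2}$ be the group of parabolic translations in $\mathbf G$ that fix $p$ and preserve each wall of $\mathcal F$ through $p$. We write translation groups additively. Equivariance of families of subgroups always refers to conjugation.

**Proposition 4.1.** *Let $L_p\subset V_p$ be a $\Gamma$-equivariant family of lattices. For every sufficiently divisible positive integer $m$, put*
$$R_H=\langle mL_p:p\in\mathcal P\cap\partial H\rangle\qquad(H\in\mathcal F).$$
*Then there is an equivariant family of finite-index subgroups $\dot K_H\le\Gamma_H$, containing $R_H$, with the following property.*

*For every equivariant family of finite-index subgroups $K_H\le\dot K_H$ containing $R_H$, there is a finite-index $\Gamma'\lhd\Gamma$ such that $\Gamma'_H=K_H$ for all $H$, and $(\Gamma',\mathcal F)$ is clean.*

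*Proof.*

**Step 1: coning off the cusps.** Choose equivariantly $t_p\in\Gamma_p\setminus V_p$, and set
$$\Lambda_p=m(L_p\oplus\mathbb Zt_p),\qquad R=\langle\Lambda_p:p\in\mathcal P\rangle.$$
For sufficiently divisible $m$, the following hold:

- $\Lambda_p\subset2\Gamma_p$, and so $R\lhd\Gamma$;
- the flat torus $T_p=\Lambda_p\backslash\partial B_p$ has systole greater than $4\pi$;
- $R\cap\Gamma_p=\Lambda_p$, by (R2).

Choose a smooth increasing function $\chi$ on $[0,3/2]$ that equals $\frac12\sinh r$ near $0$, equals $e^{r-3/2}$ near $3/2$, and has $\chi''>0$ for $r>0$. Such a function exists because the two endpoint tangent lines have slopes $1/2$ and $1$ and meet at $r=1$.

In the infinite cover $R\backslash\mathbb H^n$, replace each $\Lambda_p\backslash B_p$ by the cone on $T_p$ with metric
$$dr^2+\chi(r)^2g_{T_p}.$$
Call the resulting space $X$. The group $G=\Gamma/R$ acts on it properly and cocompactly. It is simply connected by van Kampen's theorem, since the $\Lambda_p$ generate $R$.

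In a cone, the sectional curvatures lie between $-\chi''/\chi$ and $-(\chi'/\chi)^2$, so they have a negative upper bound. Near its apex, the cone is the hyperbolic cone on the rescaled torus $\frac12T_p$. This torus is CAT(1), so the cone is CAT($-1$) there [BH, II.3.14]. Thus $X$ is CAT($-\kappa$) for some $\kappa>0$, and $G$ is hyperbolic.

**Step 2: convex subspaces.** Let $\mathcal E$ be any $\Gamma$-invariant spaced system. Its image in $R\backslash\mathbb H^n$ extends radially over the cones to a closed set $Y(\mathcal E)\subset X$.

Away from the apexes, this set is an embedded totally geodesic hypersurface. At an apex, it is the cone on a union of parallel subtori of $\frac12T_p$ whose Euclidean lifts are at least $\pi$ apart. A geodesic of length less than $\pi$ with endpoints in this union stays in it. The description of geodesics in a cone [BH, I.5.10] shows that $Y(\mathcal E)$ is locally convex.

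Each component $Y$ of $Y(\mathcal E)$ is therefore convex [BH, II.4.14]. The components form a locally finite $G$-invariant family. So the stabilizer of $Y$ acts cocompactly on $Y$, and is quasiconvex in $G$.

The stabilizers of distinct components have finite intersection. Otherwise the intersection would contain an element of infinite order, whose unique axis would lie in both components. Hence the stabilizers of representatives of the $G$-orbits of components form an almost malnormal collection.

**Step 3: $G$ is virtually compact special.** Let $\lambda$ be a geodesic line in $X$, with endpoints $u,v$. The coned-off images of the $B_p(\varepsilon_0)$ are compact and uniformly separated, so $\lambda$ has a point outside all of them. The unit segment starting there lies in the unmodified hyperbolic region. It therefore crosses transversally a component $Y$ of some $Y(\mathcal A_j)$.

By convexity, $\lambda$ meets $Y$ only at this crossing, and its distance from $Y$ tends to infinity in both directions.

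Consider the walls of $\mathcal A_j$ that project into $Y$. Color their complementary regions alternately black and white. At any $p$, this family contains either all or none of the walls of $\mathcal A_j$ through $p$. Since $\Lambda_p\subset2\Gamma_p$, each $\Lambda_p$ preserves the coloring. So the coloring descends to $X\setminus Y$, and the two rays of $\lambda$ have different colors.

Let $C$ be the subgroup, of index at most two in the stabilizer of $Y$, that preserves the colors. By hyperbolicity, two points close to a given point of $\partial X\setminus\partial Y$ are joined by a geodesic missing $Y$. The coloring thus extends to a locally constant $C$-invariant coloring of $\partial X\setminus\partial Y$, which separates $u$ from $v$.

The subgroup $C$ is quasiconvex with limit set $\partial Y$. It has codimension one, since each color contains a ray diverging from $Y$. Now (R3) applies.

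**Step 4: the components of $Y(\mathcal F)$.** A component $Y$ corresponds to a component $\mathcal T$ of $R\backslash\mathcal I$.

For a wall vertex $H$, let $\widehat H$ be $(R\cap\Gamma_H)\backslash H$ with each end coned off separately. The group of the end at $p$ is $\Lambda_p\cap V_p=mL_p$. Hence
$$\pi_1\widehat H=(R\cap\Gamma_H)/R_H.$$

The space $Y$ is obtained from the $\widehat H$ by identifying apexes according to $\mathcal T$. So $\pi_1Y$ is the free product of $\pi_1\mathcal T$ and the groups $\pi_1\widehat H$. But $Y$ is convex, and hence simply connected. We conclude that **$\mathcal T$ is a tree and $R\cap\Gamma_H=R_H$.**

The stabilizer $D\le G$ of $Y$ acts on $\mathcal T$ with finite quotient. Wall vertices have stabilizers $\Gamma_H/R_H$. Cusp vertices and edges have finite stabilizers. Each cusp vertex has degree at least two, since $\Lambda_p\subset2\Gamma_p$.

**Step 5: the cover.** Apply (R4) to the groups $D$, one for each $G$-orbit of components. Shrink the resulting subgroups $\dot D$ so that each is torsion-free and normal in $D$, and extend this choice by conjugation to all components. Let $\dot K_H$ be the preimage in $\Gamma_H$ of the relevant $\dot D$.

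Suppose the $K_H$ are given. The groups $K_H/R_H$ are torsion-free, so they meet the edge groups of $D$ trivially. In the graph of groups for $D$, replace each $\Gamma_H/R_H$ by $\Gamma_H/K_H$. This gives a finite graph of finite groups. Its fundamental group is $\overline D=D/K$, where $K\le\dot D$ is generated by the groups $K_H/R_H$ at all wall vertices of $\mathcal T$. Its Bass–Serre tree is the locally finite tree $K\backslash\mathcal T$.

The group $\overline D$ is virtually free, and hence residually finite. Choose a finite-index normal subgroup inside $\dot D/K$ whose nontrivial elements move every vertex by more than $6$. Let $E\le\dot D$ be its preimage. Then
$$E\cap(\Gamma_H/R_H)=K_H/R_H,$$
and $E\backslash\mathcal T$ has no cycle of length at most $6$. Since $E$ is torsion-free, the quotient map preserves the degrees of cusp vertices.

By (R4), some finite-index $G'\lhd G$ meets each $D$ in the chosen $E$. Its preimage $\Gamma'$ satisfies $\Gamma'_H=K_H$. The components of $\Gamma'\backslash\mathcal I$ are copies of the graphs $E\backslash\mathcal T$, so $(\Gamma',\mathcal F)$ is clean. ∎

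## 5. The building blocks

A cusp of a hyperbolic manifold with totally geodesic boundary is *annular* if its cross-section is a flat $(n-2)$-torus times an interval. It joins two ends of the boundary. *Crossing* the cusp identifies the fundamental groups of these two ends.

A *frame* of a rational vector space is an ordered basis, up to changing the sign of its first vector. A frame determines a lattice. A frame or an orientation of a torus end means one of $\pi_1\otimes\mathbb Q$. For a connected orientable manifold, orienting one end is equivalent to orienting the manifold.

**Proposition 5.1.** *There exist the following data, where both manifolds have finitely many components:*

- *an orientable hyperbolic $n$-manifold $\mathcal B$ with totally geodesic boundary;*
- *an oriented hyperbolic $(n-1)$-manifold $N$ with torus ends;*
- *a finite group $\mathcal D$ of orientation-preserving isometries of $N$ that preserves each component;*
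- *for each component of $\partial\mathcal B$, an isometry onto a component of $N$, called its marking. Every component of $N$ occurs.*

*They satisfy the following conditions.*

**(a)** *Every component of $\mathcal B$ has a cusp, and all cusps are annular. No cusp joins a boundary component to itself, and no two cusps join the same pair of boundary components. Every component of $N$ has at least two ends.*

**(b)** *The ends of $N$ carry frames that are preserved by $\mathcal D$ and, via the markings, by crossing cusps of $\mathcal B$.*

**(c)** *The action of $\mathcal D$ and the crossings of cusps generate an equivalence relation with a single class on the oriented ends of $N$. Here each end is taken with both orientations.*

*Proof.* Fix a full spaced system $\mathcal F$, invariant under $\Gamma$, with quotient $\Sigma\subset M$. Choose representatives $p_1,\dots,p_l$ of the cusps, and walls $H_i\in\mathcal F$ through $p_i$.

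By (1), there are $g_i\in\mathbf G$ with
$$g_i(H_i,p_i)=(H_1,p_1).$$
For $g_1$, choose the reflection in a rational hyperplane through $p_1$ orthogonal to $H_1$. It acts on $V_{p_1}$ as a reflection, so it preserves a frame $\theta_{p_1}$ and reverses orientation.

Put $\theta_{p_i}=g_i^{-1}\theta_{p_1}$, and extend $\Gamma$-equivariantly to frames $\theta_p$ of all the $V_p$.

**Step 1: isolating the wall $H_i$.** For $1\le i\le l$, Proposition 4.1 gives a finite-index subgroup
$$\Gamma^i\le\Gamma\cap g_i^{-1}\Gamma g_i$$
such that $(\Gamma^i,\mathcal F)$ is clean.

Call the walls in $\Gamma^iH_i$ *special*. Call a cusp point *exceptional* if it lies on a special wall but not in $\Gamma^ip_i$. Call a wall of $\mathcal F$ *ordinary* if it is not special and passes through no exceptional point.

Every non-exceptional point lies on an ordinary wall. To check this, work in $\Gamma^i\backslash\mathcal I$.

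- The cusp vertex of $p_i$ has a non-special neighbor. If that neighbor were adjacent to an exceptional cusp, there would be a 4-cycle.
- A cusp vertex not adjacent to the special vertex has two distinct neighbors. If both were adjacent to exceptional cusps, there would be a cycle of length 4 or 6.

Thus the special and ordinary walls form a full spaced $\Gamma^i$-invariant system $\mathcal F^i$.

Define new frames at the cusp points of $H_i$ by
$$\theta^i_p=g_i^{-1}\theta_{g_ip}.$$
This rule is $\Gamma^i_{H_i}$-equivariant, because $g_i\Gamma^ig_i^{-1}\le\Gamma$. Since there are no double edges, $\Gamma^i$-equivalent cusp points of $H_i$ are already $\Gamma^i_{H_i}$-equivalent. Also, $\Gamma^i_p$ acts trivially on $V_p$. So the rule extends equivariantly to the cusp points of all special walls.

Elsewhere put $\theta^i_p=\theta_p$. Since $\theta^i_{p_i}=\theta_{p_i}$, the two families of frames agree at every non-exceptional point.

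Finally, put $\Gamma^0=\Gamma$, $\mathcal F^0=\mathcal F$ and $\theta^0=\theta$, and call all walls ordinary when $i=0$.

**Step 2: matching the hypersurfaces.** For each $0\le i\le l$, choose representatives $H$ of the $\Gamma^i$-orbits in $\mathcal F^i$, using $H_i$ for the special orbit. Set $a=a_{i,H}=g_i$ for the special representative, and $a=1$ for the others. In every case:

- $aH\in\mathcal F$;
- $a\Gamma^i_Ha^{-1}$ has finite index in $\Gamma_{aH}$;
- $a\theta^i_p=\theta_{ap}$ for all cusp points $p$ of $H$.

Apply Proposition 4.1 to each $(\Gamma^i,\mathcal F^i)$, using the lattices spanned by $\theta^i$ and a common value of $m$. Denote the resulting groups by $R^i_H$ and $\dot K^i_H$. The third property gives
$$aR^i_Ha^{-1}=R^0_{aH}.$$

For $J\in\mathcal F$, let $K_J$ be the intersection of the groups
$$(\gamma a)\dot K^i_H(\gamma a)^{-1},$$
over all representatives $(i,H)$ and all $\gamma\in\Gamma$ with $\gamma aH=J$. These are finitely many finite-index subgroups of $\Gamma_J$, and each contains $R^0_J$. The family $(K_J)$ is $\Gamma$-equivariant.

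The group $a^{-1}K_{aH}a$ is normal and of finite index in $\Gamma^i_H$, and it lies between $R^i_H$ and $\dot K^i_H$. Extend these choices equivariantly. Proposition 4.1 gives clean pairs $(\widehat\Gamma^i,\mathcal F^i)$ with
$$\widehat\Gamma^i_H=a^{-1}K_{aH}a.$$
Let $\widehat\Sigma^i\subset\widehat M^i$ be the corresponding hypersurfaces and manifolds. Define
$$N=\bigsqcup_{J\in\Gamma\backslash\mathcal F}K_J\backslash J,\qquad \mathcal D=\prod_{J\in\Gamma\backslash\mathcal F}\Gamma_J/K_J,$$
and orient $N$ arbitrarily. The maps $a$, composed with elements of $\Gamma^i$ and $\Gamma$, identify each component of $\widehat\Sigma^i$ isometrically with a component of $N$.

Let $\mathcal B$ be the disjoint union of the $\widehat M^i$, cut along the $\widehat\Sigma^i$. Give the two sides of each cut the same marking.

**Step 3: verification.** Fullness makes every cusp of $\mathcal B$ annular. Cleanness excludes loops and repeated pairs in (a). The assertion about two ends follows from the choice of $\Gamma_*$. The markings take $\theta^i$ to $\theta$, which proves (b).

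An oriented end of $N$ has a *type* $(j,o)$: it maps into the cusp of $M$ at $p_j$, and it induces the orientation $o$ of $V_{p_j}$.

The group $\mathcal D$ is transitive on the lifts of each oriented end of $\Sigma$. Consecutive ends of $\Sigma$ in a cusp of $M$ have lifts joined by an annular cusp coming from $\widehat M^0$. So all oriented ends of a given type are equivalent.

For $i\ge1$, the cusp of $\widehat M^i$ at $p_i$ meets both the image of $H_i$ and the image of an ordinary wall. Crossing the annular cusps between them gives
$$(i,o)\sim(1,g_io).$$
For $i=1$, this identifies the two orientations of $V_{p_1}$. Hence all types are equivalent, which proves (c). ∎

## 6. Realizing permutations by gluing

Write $\overline N$ for $N$ with the opposite orientation. A *port* is a copy of a component of $N\sqcup\overline N$. All gluings and identifications below are given, in the markings, by elements of $\mathcal D$. In particular, they preserve frames.

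Gluing finitely many components of $\mathcal B$ along pairs of boundary components gives a complete manifold. Indeed, in every annular cusp choose the cross-section whose torus factor has one fixed small volume. These cross-sections match under every gluing isometry.

Let $S,S'$ be finite disjoint unions of ports. A *passage* from $S$ to $S'$ is a finite union of components of the following two kinds, which together use each port exactly once.

- A *thick* component is a connected oriented manifold glued from copies of components of $\mathcal B$. Each boundary component is identified with a port of $S$, reversing orientation, or with a port of $S'$, preserving orientation. Every cusp must be annular and must join an end of $S$ to an end of $S'$.
- A *thin* component is an orientation-preserving identification of a port of $S$ with a port of $S'$.

A passage induces a bijection from the ends of $S$ to those of $S'$. Passages compose by gluing. Reversing a passage, together with its orientation, induces the inverse bijection.

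**Lemma 6.1.** *Let a cusp $c$ of $\mathcal B$ join boundary components $F$ and $F'$, and give $F$ either orientation. There is a passage without thin components in which $F$ is incoming, $F'$ is outgoing, and $c$ is the only cusp joining them.*

*Proof.* Start with the component of $\mathcal B$ containing $c$. Give its boundary components distinct colors $1,\dots,t$, with $F$ colored 1 and $F'$ colored 2. By (a), each cusp joins different colors.

If $t\ge3$, double along all boundary components of color $t$. Keep the remaining colors on the first copy. On the second copy, permute the colors $1,\dots,t-1$ cyclically.

A cusp of the double is either a copy of an old cusp, or joins a boundary component to its mirror image. In both cases it is annular and joins different colors. No new cusp joins two boundary components of the first copy.

Repeat until only two colors remain. Declare color 1 incoming and color 2 outgoing, and orient the manifold as required by $F$. ∎

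Let $S_\nu$ consist of $\nu$ copies of $N\sqcup\overline N$. Its ends comprise $\nu$ copies of each oriented end of $N$. The passages from $S_\nu$ to itself induce a permutation group $\Pi_\nu$ on these ends.

**Proposition 6.2.** *There are $\nu_0$ and $C_1$ such that, for $\nu\ge\nu_0$, every even permutation of the ends of $S_\nu$ is induced by a passage of volume at most $C_1\nu$ without thin components.*

*Proof.* Let $W:S\to S'$ be a passage from Lemma 6.1, with $c$ joining the end $\omega$ of $F$ to the end $\omega'$ of $F'$. We need only finitely many such passages. For $\nu$ large, we can therefore place disjointly in $S_\nu$ the sets $S$ and $S'$, a further copy $F_1$ of $F$, and a further copy $F_2$ of $F'$.

The passage $W$, its reverse, and the identity on the other ports together induce an involution $\beta\in\Pi_\nu$. Let $\tau\in\Pi_\nu$ exchange $F$ with $F_1$, and let $\tau'\in\Pi_\nu$ exchange $F'$ with $F_2$.

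By Lemma 6.1, the supports of the involutions $\beta\tau\beta^{-1}$ and $\tau'$ meet in the single point $\omega'$. Therefore
$$(\beta\tau\beta^{-1}\tau')^2$$
is a 3-cycle. Its support consists of one copy of $\omega$ and two copies of $\omega'$.

Consider the equivalence relation generated by lying in the support of a common 3-cycle of $\Pi_\nu$. It is $\Pi_\nu$-invariant, and it has the following properties.

- All copies of a given oriented end are equivalent. Indeed, every oriented end occurs as $\omega'$, and we may permute the copies of a port arbitrarily.
- Oriented ends related by crossing a cusp are equivalent, by the 3-cycle above.
- Oriented ends in the same $\mathcal D$-orbit are equivalent. To see this, apply an element of $\mathcal D$ to one copy of a port while fixing another copy.

By (c), there is only one class. A family of 3-cycles whose supports connect a finite set generates its alternating group. So $\Pi_\nu$ contains all even permutations for $\nu\ge\nu_0$, where we take $\nu_0\geq 3$.

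Any 3-cycle is supported in $\nu_0$ of the copies of $N\sqcup\overline N$. It is therefore induced by a passage whose volume is bounded independently of $\nu$. Every even permutation is a product of $O(\nu)$ such cycles, which gives the volume bound.

Finally, for each port, choose a passage inducing an involution $\beta$ as above that is thick at this port, and compose with its square. Doing this for all ports removes the thin components, adds volume $O(\nu)$, and leaves the permutation unchanged. ∎

## 7. Proofs of the theorems

### Closing up

Write $S_\nu=U\sqcup\overline U$, where $U$ consists of $\nu$ copies of $N$. Let $\Omega$ and $\overline\Omega$ be the corresponding sets of ends, and take any $\sigma\in\operatorname{Sym}(\Omega)$.

Extend $\sigma$ by the identity on $\overline\Omega$. If the result is odd, follow it by one transposition $(\omega_0\ \overline\omega_0)$. Realize the resulting even permutation by Proposition 6.2.

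Glue the *outgoing* copies of $U$ and $\overline U$ by the identity. All cusps are still annular, and they join each incoming end $\omega$ to the incoming end $\overline{\sigma(\omega)}$. The optional transposition does not affect this, because it exchanges two ends that have just been glued together.

Now glue the *incoming* copies of $U$ and $\overline U$ by the identity. We obtain an oriented hyperbolic manifold $M_\sigma$ without boundary, of volume at most $C_1\nu$. **Its cusps correspond to the cycles of $\sigma$.**

The manifold $M_\sigma$ contains an embedded co-oriented copy of $U$ that meets every component. Cutting along this copy recovers $\sigma$.

Each cusp cross-section is the mapping torus of an isometry of a flat $(n-2)$-torus. Its linear part preserves a frame, by (b), so it is either the identity or a reflection. Since $M_\sigma$ is orientable, it is the identity. Thus every cross-section is an $(n-1)$-torus.

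Suppose that $N$ has $a$ ends and $b$ components. By (a), we have $a\ge2b$. Take $\nu\ge\max(k,\nu_0)$, and choose $k-1$ ends in distinct components of $U$. Let $\sigma$ fix these ends and permute all the others in a single cycle. There are
$$(a\nu-k)! \tag{2}$$
such permutations.

For each of them, $M_\sigma$ has exactly $k$ cusps. It is connected, since the long cycle meets every component of $U$. This proves existence.

### Counting

**Lemma 7.1.** *Let $F$ be a connected hyperbolic $(n-1)$-manifold, let $x\in F$, and let $\varepsilon>0$. There is $C_2$ such that every hyperbolic $n$-manifold $M$ admits at most $C_2\operatorname{vol}(M)$ co-oriented totally geodesic isometric embeddings of $F$ for which the injectivity radius at the image of $x$ is at least $\varepsilon$.*

*Proof.* Write $F=\Lambda\backslash\mathbb H^{n-1}$, and extend $\Lambda$ to act on $\mathbb H^n$ preserving both sides. Write $M=\Delta\backslash\mathbb H^n$, and fix a lift $\tilde x$ of $x$.

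An embedding as in the statement is determined by a coset $\Delta g\in\Delta\backslash\operatorname{Isom}(\mathbb H^n)$ with $g\Lambda g^{-1}\le\Delta$. Nontrivial elements of $g^{-1}\Delta g$ move $\tilde x$ by at least $\varepsilon$.

Fix a finite generating set of $\Lambda$. Choose a small connected identity neighborhood $O$ such that, for all $u\in OO^{-1}$ and all generators $\lambda$, both $u$ and $\lambda^{-1}u\lambda u^{-1}$ move $\tilde x$ by less than $\varepsilon$. Then $gO$ injects into $\Delta\backslash\operatorname{Isom}(\mathbb H^n)$.

Suppose that the images of $gO$ and $g'O$ meet, for two such embeddings. We may assume $g'=gu$ with $u\in OO^{-1}$. Each $\lambda^{-1}u\lambda u^{-1}$ then belongs to $g^{-1}\Delta g$, and so is trivial. Thus $u$ centralizes $\Lambda$ and fixes $\partial\mathbb H^{n-1}$ pointwise. Since $u$ preserves orientation, $u=1$.

Distinct embeddings therefore give disjoint sets of the same positive Haar measure. The total measure is proportional to $\operatorname{vol}(M)$. ∎

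*Proof of Theorem A.* Fix a base point in each component of $N$. Along a component of $U$, the manifold $M_\sigma$ is formed by gluing two boundary components of blocks, in one of finitely many ways. So the injectivity radii at the base points have a positive lower bound independent of $\sigma$ and $\nu$.

The manifold $U$ has $b\nu$ components, and its co-oriented embedding determines $\sigma$. By Lemma 7.1, a given isometry class arises from at most $(C_3\nu)^{b\nu}$ permutations, where $C_3$ is independent of $\nu$ and $k$. By (2), the number of isometry classes is at least
$$\frac{(a\nu-k)!}{(C_3\nu)^{b\nu}}
=\exp\big((a-b)\nu\ln\nu+O_k(\nu)\big)\ \ge\ \nu^{\nu/2}$$
for large $\nu$.

By Mostow–Prasad rigidity, distinct isometry classes are not homeomorphic. Taking $\nu=\lfloor V/C_1\rfloor$ proves the theorem with $c=1/(3C_1)$. ∎

*Proof of Theorem B.* Every gluing map is locally the restriction of an element of $\mathbf G$, and $\mathbf G$ contains the reflections in all walls. Hence the holonomy group of $M_\sigma$ lies in $O^+(f,\mathbb Q)$.

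Suppose that lattices in $O^+(f,\mathbb Q)$ and $O^+(f',\mathbb Q)$ give commensurable manifolds. Then finite-index subgroups of them are conjugate by a real matrix carrying $f$ to $f'$. These subgroups are absolutely irreducible, so each spans $M_{n+1}(\mathbb Q)$. By the Skolem–Noether theorem, the conjugating matrix is a scalar multiple of a rational matrix. So $f$ and $f'$ are similar over $\mathbb Q$; this is the commensurability criterion used in [GPS].

There are infinitely many similarity classes of rational forms of signature $(n,1)$, and our construction applies to each of them. ∎
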